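\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\numberwithin{equation}{section}

\begin{document}

\title{Death on the critical curve and a spherical front for a stochastic reaction diffusion system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the stochastic reaction diffusion system of Mueller and Tribe, in which a population with branching noise feeds on a nutrient that is not replaced. In dimensions two and three we prove that the population dies out on the critical curve. At every point below the curve with a positive death rate, we prove that a surviving population lives near a sphere which expands at a deterministic speed, strictly smaller than the speed without noise. The proofs represent solutions as first passage percolation on a directed graph of super-Brownian excursions, and use a selection inequality that holds for percolation on any finite directed graph.
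\end{abstract}

\section{Introduction}
\subsection{Statement of results}

Mueller and Tribe \cite{MT} introduced the system
\begin{equation} \label{spde}
\left\{ \begin{array}{ll}
\partial_t u = \Delta u + \beta uv - \gamma u + \sqrt{u}\,\dot W, \quad & u_0=\mu,\\
\partial_t v = -uv, & v_0=1,
\end{array}\right.
\end{equation}
on $\R^d$, $d\le 3$. Here $u$ is a population, $v$ is a nutrient, $\dot W$ is space-time white noise, $\mu$ is a finite measure and $\beta,\gamma\ge0$. A solution \emph{survives} if $u_t\neq0$ for all $t$.

They proved that for each $(\beta,\gamma)$ the probability of survival is either zero for all $\mu$ (\emph{certain death}) or positive for all $\mu\ne0$ (\emph{possible life}). Death is certain when $d=1$. When $d=2,3$ there is a non-decreasing function $\Psi$, with $\Psi(\beta)<\beta$ for $\beta>0$, such that life is possible for $\gamma<\Psi(\beta)$ and death is certain for $\gamma>\Psi(\beta)$. Moreover $\Psi(\beta)>0$ for large $\beta$, and for all $\beta>0$ if $d=3$.

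This leaves two questions about the large time behaviour, both raised in \cite[Section 1.1]{MT}. What happens on the critical curve? And does a surviving population form a front that moves at linear speed? The following theorems answer the first question, and the second whenever $\gamma>0$.

\begin{Theorem} \label{death}
Let $d=2$ or $3$. The set of $(\beta,\gamma)$ for which life is possible is open in $[0,\infty)^2$. Hence death is certain when $\gamma=\Psi(\beta)$, and life is possible if and only if $\gamma<\Psi(\beta)$.
\end{Theorem}

\begin{Theorem} \label{front}
Let $d=2$ or $3$ and $0<\gamma<\Psi(\beta)$. There is a constant $c_*=c_*(\beta,\gamma,d)$, with
\[ 0<c_*<2\sqrt{\beta-\gamma}, \]
such that for every compactly supported $\mu$, almost surely on the event of survival,
\[ t^{-1}\,\mathrm{supp}(u_t)\ \longrightarrow\ \{x\in\R^d:|x|=c_*\} \quad\mbox{as } t\to\infty \]
in the Hausdorff metric.
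\end{Theorem}

\noindent\textbf{Remarks}

\noindent\textbf{1.} For $\gamma>0$ there are therefore only two regimes: certain death, and possible life on a ballistic front. The number $2\sqrt{\beta-\gamma}$ is the wave speed given by linearizing the noiseless system ahead of the front, so the noise always slows the front down. The assumption $\gamma>0$ gives exponential tails for the excursions defined below, and our proof of Theorem \ref{front} needs these.

\noindent\textbf{2.} The survival probability is upper semicontinuous in $(\beta,\gamma)$ by \cite[Section 3.3]{MT}. By Theorem \ref{death} it tends to zero as the critical curve is approached.

\noindent\textbf{3.} It was conjectured in \cite{MT} that in $d=2$ death is certain for $\gamma=0$ and small $\beta$. This is a short by-product of our construction (Proposition \ref{smallbeta}). So there is a $\beta_c\in(0,\infty)$ such that, for $d=2$ and $\gamma=0$, life is possible exactly when $\beta>\beta_c$.

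\noindent\textbf{4.} The closest continuum result that we know is that of Lalley, Perkins and Zheng \cite{LPZ}. They proved a phase transition and local extinction for the one parameter equation that arises formally from (\ref{spde}) as $\beta\to\infty$. Their theorems do not cover the critical point or give a speed. For epidemics on $\Z^d$, shape theorems are due to Cox and Durrett \cite{CD} for $d=2$ and to Andjel, Chabot and Saada \cite{ACS} for $d\ge3$.

\subsection{The main ideas and the layout of the paper}

Solutions of (\ref{spde}) satisfy no comparison principle at fixed times, and \cite{MT} compares total occupation measures instead. To keep track of time, we write a solution as a sum of super-Brownian excursions. Their starting times are first passage times in a random directed graph, and these times are monotone. This is a continuum version of the percolation description of lattice epidemics \cite{Ku,CD}.

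Theorem \ref{death} then says that the graph does not percolate at criticality. The argument of Bezuidenhout and Grimmett \cite{BG} for the contact process does not apply, because consumed nutrient stays consumed. The difficulty is the same as for critical percolation on $\Z^3$: an exploration that reaches a set $A$ may spoil the chance of continuing from $A$.

Kozma and Nitzan \cite{KN} reduced the problem on $\Z^d$ to the inequality
\begin{equation} \label{KN}
P[o\leftrightarrow b]\ \ge\ P[o\leftrightarrow A]\,\min_{a\in A}P[a\leftrightarrow b]
\end{equation}
for undirected graphs. This was proved in 2026; see \cite{Le,OAI} and the accounts in \cite{BR,Go2,Jo}. Our graph is directed, and for directed graphs (\ref{KN}) is false. For example, let $|A|=3$, and for $a\in A$ open the edges $(o,a)$ and $(a,b)$ with probability $1/2$ and the edge $(a,o)$ with probability one. The left side is then $\frac{37}{64}$ and the right side is $\frac78\cdot\frac{46}{64}$. We prove and use the following replacement.

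\begin{Theorem}[Selection inequality] \label{select}
Open the edges of a finite directed graph independently, with arbitrary probabilities. Let $o$ be a vertex and $A$ a set of vertices. For each $a\in A$ let $E_a$ be an increasing event. Then
\[
P\big[\mbox{there is no $a\in A$ such that $o\to a$ and $E_a$ occurs}\big]
\ \le\ \max_{a\in A}P[E_a^c]+\sqrt{\frac{2}{\log(1/P[o\not\to A])}}.
\]
\end{Theorem}

The bound does not depend on $|A|$, and the $E_a$ need not be connection events. We shall take $E_a$ to be the event that $a$ has a high \emph{conditional} probability of continuing. This gives a dynamic renormalization in the manner of Grimmett and Marstrand \cite{GM} and of \cite{KN}, without sprinkling and without accumulation of errors.

Flammant \cite{Fl} has proposed a finite graph conjecture that also attaches an increasing event to each target vertex. He observed that the conditional probabilities of such events are martingales that move up when an explored edge is open, and we use the same observation. The other inputs to Theorem \ref{select} are an inequality of van den Berg, H\"aggstr\"om and Kahn \cite{BHK} and the weights constructed in section \ref{s3}.

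For Theorem \ref{front} we show that any vertex with a long outgoing path leads quickly to any nearby vertex with a long incoming path. The use of successive fresh shells for this, and the subadditive argument that follows, are modelled on \cite{GM,ACS,CD}.

\textbf{Layout.} Section \ref{s2} constructs solutions from the graph. Section \ref{s3} proves Theorem \ref{select} and can be read on its own. Theorems \ref{death} and \ref{front} are proved in sections \ref{s4} and \ref{s5}. Section \ref{s6} treats small $\beta$ in $d=2$.

\noindent\textbf{Notation.} From now on $d\in\{2,3\}$. We write $B(x,r)$ for the open Euclidean ball, $\langle f,g\rangle=\int fg\,dx$ and $G_t=e^{-\gamma t}e^{t\Delta}$. Positive constants $c,C$ may change from line to line.

\section{A graphical construction of solutions} \label{s2}

As in \cite{MT}, a solution is a continuous adapted measure valued process $u$, with a predictable non-increasing $v$, such that for $\phi\in C_b^2(\R^d)$
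\begin{equation} \label{mp}
u_t(\phi)=\mu(\phi)+\int_0^t u_s(\Delta\phi+\beta v_s\phi-\gamma\phi)\,ds+m_t(\phi),
\qquad \langle 1-v_t,\phi\rangle=\int_0^t u_s(v_s\phi)\,ds.
\end{equation}
Here $m(\phi)$ is a continuous local martingale with bracket $\int_0^t u_s(\phi^2)ds$. We use two further results from \cite[Sections 2.1 and 3.3]{MT}. The law of $u$ is unique. For compactly supported $\mu$, survival is almost surely equivalent to $\int_0^\infty u_t\,dt$ having unbounded support.

\subsection{Results on excursions}

When $\beta=0$ the solution is a Dawson--Watanabe (DW) process. Let $\N=\N^\gamma$ be its excursion measure from the origin. The following facts are standard \cite{LG,Pe}.

The measure $\N$ is rotation invariant and is carried by continuous measure valued paths $\omega$ that are non-zero exactly on an interval $(0,\zeta)$. At positive times $\omega$ has the DW transition law, and
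\[ \N[\omega_t(\phi)]=G_t\phi(0),\qquad \N[\omega_t(1)^2]\le t,\qquad \N[\zeta>t]\le 2/t. \]
The support of $\int_0^\infty\omega_t\,dt$ is compact and connected and contains $0$. Let $R$ be the largest modulus of a point in this support, and let $\sigma=\int_0^\infty\omega_t(1)dt$. Girsanov's formula gives
\begin{equation} \label{girs}
d\N^\gamma=e^{-\gamma^2\sigma/2}\,d\N^0 .
\end{equation}

By Sugitani \cite{Su}, $\int_s^t\omega_r\,dr$ has a density $\ell(s,t,y)$ that is jointly continuous for $0<s\le t$. Put $\ell(t,y)=\lim_{s\downarrow0}\ell(s,t,y)$ and $\ell(y)=\ell(\zeta,y)$. Then $\ell(y)$ is lower semicontinuous. For almost every $y$, the function $t\mapsto\ell(t,y)$ is finite and continuous and vanishes at $0$. We use the same notation for a DW process.

Define the \emph{size} of an excursion by $\|\omega\|=\max(R,\zeta^{1/2},\sigma^{1/4})$. Dilating space by $r$, and time and mass by $r^2$, multiplies the size by $r$, multiplies $\ell$ by $r^{4-d}$, and maps $\N^0$ to $r^2\N^0$. With (\ref{girs}) this gives
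\begin{equation} \label{tails}
\N[\|\omega\|>r]\le Cr^{-2},\qquad \N[\sigma;\|\omega\|\le r]\le Cr^2 .
\end{equation}
If $\gamma>0$ then also
\begin{equation} \label{exptail}
\N[\|\omega\|>r]\le Ce^{-cr}\quad\mbox{for } r\ge1 .
\end{equation}
For $\sigma$ this follows from (\ref{girs}), and for $\zeta$ from $\N[\zeta>t]=2\gamma/(e^{\gamma t}-1)$. Finally $\N[R>r]\le\psi(0)$, where $\psi$ is the maximal solution of $\Delta\psi=\psi^2/2+\gamma\psi$ in $B(0,r)$. This function is bounded on $B(0,r-1)$ uniformly in $r$ and satisfies $\Delta\psi\ge\gamma\psi$, so $\psi(0)\le Ce^{-cr}$.

\subsection{The excursion graph}

The \emph{vertices} are the points $j=(x_j,\omega^j)$ of a Poisson process of intensity $\beta\,dx\,\N(d\omega)$. We call $x_j$ the \emph{root} of $j$ and regard $\omega^j$ as translated to $x_j$. Its lifetime and densities are written $\zeta_j$ and $\ell_j$. Let $(\xi_{ij})$ be independent rate one exponential variables. Draw an edge from $i$ to $j\neq i$ if $\ell_i(x_j)>\xi_{ij}$, and give it the time
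\[ \tau_{ij}=\inf\{t:\ell_i(t,x_j)>\xi_{ij}\}. \]
For an edge we have $\tau_{ij}<\zeta_i\le\|\omega^i\|^2$ and $|x_j-x_i|\le\|\omega^i\|$.

Paths are finite, directed and self-avoiding. We say that $i$ \emph{leads to} $j$ if there is a path from $i$ to $j$, and let $T(i,j)$ be the infimum of the total times of such paths. A path is \emph{in} a set if its roots are.

Given a compactly supported $\mu$, add a vertex $o$ whose mark $\omega^o$ is an independent DW process started from $\mu$. It has outgoing edges only, defined in the same way. Put $T_j=T(o,j)$ and
\[ L_t(x)=\sum_j\ell_j\big((t-T_j)_+,x\big), \]
where the sum includes $o$.

\begin{Proposition} \label{rep}
There is a continuous measure valued process $u$ with $\int_0^tu_s\,ds=L_t(x)dx$, and $u$ has the law of the solution of (\ref{spde}).
\end{Proposition}

\pf For $\delta>0$ keep only the vertices with $\zeta_j>\delta$, which have finite intensity. For $j\ne o$ replace $\ell_j(t,\cdot)$ by $\ell_j(\delta,t\vee\delta,\cdot)$. Let $T^\delta_j$ and $L^\delta$ be the resulting times and field. Then $L^\delta$ is the occupation density of
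\[ u^\delta_t=\omega^o_t+\sum_{j\ne o}\omega^j_{t-T_j^\delta}\,\mathbf 1(t-T^\delta_j\ge\delta). \]

A vertex has no effect until time $\delta$ after it is triggered. So this system can be built on successive intervals of length $\delta$, on each of which $u^\delta$ is a finite sum of independent DW processes. The $\xi_{ij}$ are memoryless. Hence the vertices not triggered by time $t$ are conditionally Poisson with intensity $\beta e^{-L^\delta_t(x)}dx\,\N(d\omega;\zeta>\delta)$, and triggering has compensator $\beta\,d_t(1-e^{-L_t^\delta(x)})\,dx\,\N(d\omega;\zeta>\delta)$.

Reveal $\omega^j_\delta$ when $j$ is triggered, and the rest of $\omega^j$ as it is used. For $\phi\in C^2_b$ we obtain
\begin{equation} \label{mpd}
u^\delta_t(\phi)=\mu(\phi)+\langle L^\delta_t,\Delta\phi-\gamma\phi\rangle
+\beta\big\langle1-e^{-L^\delta_{(t-\delta)_+}},G_\delta\phi\big\rangle+m^\delta_t(\phi)+J^\delta_{(t-\delta)_+}(\phi).
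\end{equation}
Here $m^\delta(\phi)$ is a continuous martingale with bracket $\langle L_t^\delta,\phi^2\rangle$. The martingale $J^\delta(\phi)$ is the compensated sum of the $\omega^j_\delta(\phi)$, so $E[J_t^\delta(\phi)^2]\le\beta\delta\|\phi\|_\infty^2E\langle L^\delta_t,1\rangle$. Gronwall's lemma gives $E[u^\delta_t(1)]\le\mu(1)e^{\beta t}$.

As $\delta\downarrow0$ each edge time decreases to $\tau_{ij}$. Therefore $T^\delta_j\downarrow T_j$ and $L^\delta_t\uparrow L_t$ almost everywhere. In particular $L_t$ is integrable, and by dominated convergence $t\mapsto L_t(x)$ is continuous for almost every $x$. So the drift terms in (\ref{mpd}) and the bracket of $m^\delta(\phi)$ converge locally uniformly to continuous limits, while $J^\delta(\phi)\to0$. It follows that $u^\delta(\phi)$ is tight with continuous limit points. Taking for $\phi$ a smooth cut-off of the complement of a large ball gives compact containment. Thus $u^\delta$ is tight.

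Let $\tilde u$ be a limit point. It has an occupation density $\tilde L$ with the law of $L$. Passing to the limit in (\ref{mpd}) shows that
\[ \tilde u_t(\phi)-\mu(\phi)-\langle\tilde L_t,\Delta\phi-\gamma\phi\rangle-\beta\langle1-e^{-\tilde L_t},\phi\rangle \]
is a continuous local martingale with bracket $\langle\tilde L_t,\phi^2\rangle$. Since $\tilde u_s(dx)ds=d_s\tilde L_s(x)dx$, the chain rule gives $\langle1-e^{-\tilde L_t},\phi\rangle=\int_0^t\tilde u_s(e^{-\tilde L_s}\phi)ds$. So $(\tilde u,e^{-\tilde L})$ solves (\ref{mp}), and the proposition follows from uniqueness in law. \qed

We use this version of $u$ from now on. By continuity, $u_t\ge\omega^j_{t-T_j}$ for all $t\ge T_j$.

\subsection{Small excursions and a characterization of life} \label{s2.3}

The graph is invariant under rotations and mixing under translations. It satisfies Harris' inequality: apply that inequality to the edges given the vertices, and then to the Poisson process \cite{LP}.

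Let $A_0,\dots,A_n$ be sets of excursions. Consider the paths $(j_0,\dots,j_n)$ with $\omega^{j_k}\in A_k$ whose first root lies in a set $D$. Since $\int(1-e^{-\ell(y)})dy\le\sigma$, the Mecke formula \cite{LP} bounds their expected number by
\begin{equation} \label{mecke}
|D|\,\beta\N[A_n]\prod_{k<n}\beta\N[\sigma;A_k].
\end{equation}
The same bound holds if it is the last root that lies in $D$.

Using (\ref{tails}), fix $k_0\ge1$ such that $\beta\N[\sigma;\|\omega\|\le2^{-k}]\le4^{-1-(k-k_0)}$ for all $k\ge k_0$. A vertex is \emph{small} if its size is at most $2^{-k_0}$, and \emph{big} otherwise. Big vertices are locally finite. Small vertices are not, but they cannot travel far by themselves.

\begin{Lemma} \label{small}
For $r\ge1$ and integers $n\ge2$, the probability that some path of small vertices starts in $B(0,r)$ and has total size greater than $n$ is at most $C(r+n)^d4^{-n}$. The same $k_0$ and $C$ can be used for all $\beta\le1$.
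\end{Lemma}

\pf Stop the path when its total size first exceeds $n$. It then lies in $B(0,r+n+1)$. For $k\ge k_0$, let the $k$th piece of the path consist of the vertices after the last one of size $>2^{-k}$, up to and including the last one of size $>2^{-k-1}$.

If every piece had at most $n$ vertices, the total size would be at most $n\sum_{k\ge k_0}2^{-k}\le n$. So for some $k$ there is a path of $n+1$ vertices of size $\le2^{-k}$ whose last vertex has size $>2^{-k-1}$. By (\ref{mecke}) the expected number of these is at most $C(r+n)^d4^k4^{-n(1+k-k_0)}$. Sum over $k$. \qed

Say that a vertex \emph{escapes} if it leads to infinitely many big vertices.

\begin{Lemma} \label{escape}
Almost surely, $u$ survives if and only if $o$ leads to a big vertex that escapes. Life is possible if and only if escaping vertices exist with positive probability. In that case there are almost surely infinitely many of them.
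\end{Lemma}

\pf The vertices rooted in a bounded set have bounded sizes. So the support of $\int_0^\infty u_tdt$ is unbounded exactly when the set of roots to which $o$ leads is unbounded. By Lemma \ref{small}, each vertex leads, through small vertices alone, only to a bounded set of roots and hence to finitely many big vertices. This gives the first claim.

If $\mu\neq0$ then $E[\ell_o(x)]>0$ for every $x$. So, given the rest of the graph, $o$ has an edge to any given vertex with positive probability. This gives the second claim, and the third follows from ergodicity. \qed

We also need the law of the graph after an exploration. Add a vertex $i$ to the graph, and let $F$ be the set of vertices to which $i$ leads by paths in a Borel set $O$. Reveal $F$ one generation at a time. By the marking theorem, the remaining vertices are conditionally Poisson, with intensity unchanged outside $O$ and reduced inside $O$. The edges between them, and the edges joining $F$ to vertices rooted outside $O$, are still independent with their original probabilities. The same is true if we go on to reveal the set of vertices that lead, by paths in $O$, to a second added vertex not in $F$.

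For $D\subseteq O^c$ put
\[ Y_F(D)=\int_D\Big(1-\exp\Big(-\sum_{j\in F}\ell_j(x)\Big)\Big)dx . \]
Say that $F$ \emph{continues through} $D$ if an edge from $F$ enters a vertex rooted in $D$ that begins a path of unrevealed vertices ending at a big vertex. The path may have length zero. Stop this path at its first big vertex and count as in (\ref{mecke}). With $K=2\beta\N[\|\omega\|>2^{-k_0}]$ we obtain
\begin{equation} \label{cont}
P[\mbox{$F$ continues through $D$}\mid\mbox{the exploration}]\le K\,Y_F(D).
\end{equation}

\section{Proof of the selection inequality} \label{s3}

In this section the graph is the finite one of Theorem \ref{select}. We use the following result of van den Berg, H\"aggstr\"om and Kahn; see \cite[Theorem 1.3]{BHK} and its directed version in \cite[Section 3]{BHK}.
\begin{quote}
(BHK) Let $S$ be a set of vertices and $*$ a vertex. Conditionally on $\{S\not\to*\}$, increasing functions of the set of vertices reached from $S$ are positively correlated.
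\end{quote}
Theorem \ref{select} will follow from the existence of suitable random weights on the points of $A$ reached from $o$.

\begin{Proposition} \label{weights}
Let $0<y<\log(1/P[o\not\to A])$. There are random variables $w_a\ge0$, $a\in A$, such that
\begin{enumerate}
\item[(i)] $w_a=0$ unless $o\to a$;
\item[(ii)] $\mathrm{Cov}(w_a,f)\ge0$ for every increasing function $f$ of the edges;
\item[(iii)] $W=\sum_aw_a$ has mean $y$ and variance at most $8y$.
\end{enumerate}
\end{Proposition}

\noindent\textbf{Proof of Theorem \ref{select}.} Let $H$ be the event in the theorem and let $\epsilon=\max_aP[E_a^c]$. By (i) and (ii),
\[ E[W;H]\le\sum_aE[w_a;E_a^c]\le\epsilon y. \]
By (iii), $E[W;H]=yP[H]+\mathrm{Cov}(W,\mathbf 1_H)\ge yP[H]-\sqrt{2y}$. So $P[H]\le\epsilon+\sqrt{2/y}$. Now let $y$ increase to $\log(1/P[o\not\to A])$. \qed

\medskip\noindent\textbf{Proof of Proposition \ref{weights}.} Let $\mathcal C$ be the set of vertices reached from $o$ and let $X=|\mathcal C\cap A|$. Explore $\mathcal C$ by revealing, one at a time, edges whose tail is already known to lie in $\mathcal C$. At a stage where the revealed information is $\mathcal F$, put
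\[
g(s)=-\log E[e^{-sX}\mid\mathcal F],\qquad
\lambda(a,s)=\frac{E[\mathbf 1(a\in\mathcal C)e^{-sX}\mid\mathcal F]}{E[e^{-sX}\mid\mathcal F]}.
\]
Then $g(0)=0$ and $g'=\sum_a\lambda(a,\cdot)$. Fix $s_0$ so that $g(s_0)=y$ before anything is revealed.

We maintain multipliers $h(a,s)\in[0,1]$, initially equal to one, and set
\[
w_a=\int_0^{s_0}h\lambda\,ds,\qquad Z=\sum_a\int_0^{s_0}h^{3/2}\lambda\,ds .
\]
Initially $\sum_aw_a=Z=y$. The weights in the proposition are the values of $w_a$ when the exploration ends. At that time $\lambda(a,s)=\mathbf 1(a\in\mathcal C)$, so (i) holds.

Consider one step, which reveals an edge that is open with probability $q$. Let $g^0,\lambda^0$ be the new values if it is closed, and $g^1,\lambda^1$ the new values if it is open.

\emph{Step 1: $\lambda^1\ge\lambda^0$.} Let $S$ be the known part of $\mathcal C$ and let $x$ be the head of the edge. Delete this edge and all revealed edges. Add a vertex $*$, with an edge from each $a\in A$ to $*$ that is open with probability $1-e^{-s}$. In the resulting graph
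\[
\lambda^0(a,s)=P[S\to a\mid S\not\to*],\qquad
\lambda^1(a,s)\ge P[S\to a\mid S\not\to*,\ x\not\to*].
\]
Suppose that the set reached from $S$ is $V$, with $*\notin V$. The conditional probability of $\{x\not\to*\}$ is then its probability in the graph with $V$ removed, or one if $x\in V$. This is increasing in $V$, so the claim follows from (BHK).

\emph{Step 2: the new multipliers.} Put
\[
D=\lambda^1-\lambda^0\ge0,\qquad z=g^1-g^0,\qquad \theta=\frac{e^{-z}}{1-q+qe^{-z}}.
\]
Then $z(0)=0$ and $z'=\sum_aD\ge0$, so $0<\theta\le1$. Conditioning on the edge shows that $\lambda=\lambda^0+q\theta D$.

If the edge is closed, leave $h$ unchanged. If it is open, replace $h$ by
\[ h^1=h\,\frac{\lambda^0+\theta D}{\lambda^0+D}\le h, \]
with $0/0=1$. The new value of $h\lambda$ is $h\lambda^0$ in the first case and $h(\lambda^0+\theta D)$ in the second. Hence each $w_a$ is a martingale, and it is at least as large when the edge is open as when it is closed. The martingale $E[f\mid\mathcal F]$ has the same property if $f$ is increasing. Summing the covariances of the increments gives (ii). The martingale property also gives $E[W]=y$.

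\emph{Step 3: the variance.} Let $\nu$ be the measure on $A\times[0,s_0]$ with density $\theta D$. Let
\[ r(s)=\nu(A\times[0,s])=\int_0^s\theta z'\,ds',\qquad M=\int h\,d\nu,\qquad I=\int h^{3/2}r\,d\nu . \]
The increment of $\sum_aw_a$ has conditional variance $q(1-q)M^2$. The image of $\nu$ under $r$ is Lebesgue measure on $[0,r(s_0)]$. So for any $t>0$, H\"older's inequality and $h\le1$ give
\[ M\le t+I^{2/3}\Big(\int_t^\infty r^{-2}dr\Big)^{1/3}=t+I^{2/3}t^{-1/3}. \]
Letting $t\to\sqrt I$ shows that $M^2\le4I$.

Next we bound the decrease of $Z$. Jensen's inequality gives $(h^1)^{3/2}\lambda^1\le h^{3/2}(\lambda^0+\theta^{3/2}D)$. So the conditional mean decrease of $Z$ is at least
\[
q\sum_a\int_0^{s_0}h^{3/2}(\theta-\theta^{3/2})D\,ds\ \ge\ \frac q2\int h^{3/2}(1-\theta)\,d\nu .
\]
Also
\[ \frac{d\theta}{dz}=-\frac{(1-q)\theta}{1-q+qe^{-z}}\le-(1-q)\theta, \]
which gives $1-\theta\ge(1-q)r$. The mean decrease of $Z$ is therefore at least $q(1-q)I/2$, and this is at least one eighth of the conditional variance. Since $Z$ starts at $y$ and stays non-negative, $\mathrm{Var}(W)\le8y$. \qed

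\section{Death on the critical curve} \label{s4}

Fix $(\beta,\gamma)$ for which life is possible, so that $\beta>0$. If $d=3$ and $\gamma=0$, then life is possible at all nearby points, because $\Psi$ is positive and non-decreasing. We therefore assume in this section that $\gamma>0$ or $d=2$.

\subsection{Seeds}

An excursion is an \emph{$m$-seed} if $\ell(y)\ge1$ for all $|y|\le m+4$. Seeds are big.

\begin{Lemma} \label{seed}
For every $m$, the set of $m$-seeds has positive $\N$ measure.
\end{Lemma}

\pf For a DW process started from $\delta_0$, the field $\ell(1,2,\cdot)$ is continuous and has positive mean everywhere. So each point has a neighbourhood on which, with positive probability, this field exceeds some positive constant. Cover the ball by finitely many such neighbourhoods and add up independent copies of the process. We find $N$ such that, starting from $N\delta_0$, we have $\ell(1,2,\cdot)\ge1$ on the ball with positive probability.

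By Evans and Perkins \cite{EP}, the laws at time $1$ of DW processes with non-zero finite initial measures are mutually absolutely continuous. So the same event has positive probability from every non-zero initial measure. Apply the Markov property of $\N$ at any positive time. \qed

An \emph{$m$-source} at $x$ is an added vertex which has an edge to each vertex rooted in $B(x,m)$, independently with probability $1/2$.

\begin{Lemma} \label{onestep}
For each $\eta>0$ there is an $m$ such that the following holds for all large $n$ and all unit vectors $\e$. With probability greater than $1-\eta$, the $m$-source at $0$ leads to an $m$-seed rooted in $B(n\e,n/10)$, by a path whose intermediate vertices are rooted in $B(0,n)$.
\end{Lemma}

\pf Let $\mathbb A_n=\{n\le|x|<1.05n\}$ and $U=\mathbb A_n\cap B(n\e,n/10)$. The annulus $\mathbb A_n$ is covered by $J=J(d)$ rotations of $U$. Let $\mathcal E$ be the event that the source escapes. By Lemma \ref{escape} we may fix $m$ with $P[\mathcal E^c]<(\eta/2)^J$.

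For $n>m$ let $F_n$ be the set of vertices to which the source leads in $B(0,n)$, and write $Y_n=Y_{F_n}$. We claim that for every $M$
\begin{equation} \label{many}
P[\mathcal E,\ Y_n(\mathbb A_n)\le M]\to0\quad\mbox{as } n\to\infty .
\end{equation}

Suppose first that $Y_n(B(0,n)^c)\le M$. Split $B(0,n)^c$ into $\lceil2KM\rceil$ sets, each of $Y_n$ measure at most $1/(2K)$. By (\ref{cont}) and Harris' inequality, with conditional probability at least $2^{-\lceil2KM\rceil}$ the set $F_n$ continues through none of them, and then $\mathcal E$ fails. By L\'evy's zero-one law, $Y_n(B(0,n)^c)\to\infty$ almost surely on $\mathcal E$, along any sequence $n\uparrow\infty$.

Suppose next that $Y_n(\mathbb A_n)\le M<Y_n(B(0,n)^c)$. Then some vertex $j$ rooted in $B(0,n)$ charges $\{|x|\ge1.05n\}$ and has $\int_{\mathbb A_n}(1-e^{-\ell_j})\le M$. If $\gamma>0$, the expected number of such vertices tends to zero by (\ref{exptail}). If $\gamma=0$ and $d=2$, scaling shows that it equals
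\[
\beta\int_{B(0,1)}\N^0\Big[\int_{|y|\ge1.05}\ell(y-x)dy>0,\ \int_{\mathbb A_1}(1-e^{-n^2\ell(y-x)})dy\le\frac M{n^2}\Big]dx .
\]
The integrand is at most $\N^0[R\ge0.05]$. It tends to zero, because an excursion with connected support cannot cross $\mathbb A_1$ without charging it. This proves (\ref{many}).

By rotation invariance and Harris' inequality,
\[ P[Y_n(U)\le M]^J\le P[Y_n(\mathbb A_n)\le JM]. \]
So for each $M$ we have $P[Y_n(U)\le M]<\eta/2$ for large $n$. Given $F_n$, the number of $m$-seeds rooted in $U$ that receive an edge from $F_n$ is Poisson with mean $\beta\,\N[\mbox{$m$-seed}]\,Y_n(U)$. Choose $M$ large. \qed

\subsection{Finite approximations}

To apply Theorem \ref{select} we approximate the graph from below. Fix $m$ and a level $k\ge1$, and consider the vertices with size in $[1/k,k]$. The \emph{type} $a$ of such a vertex $j$ records
\begin{itemize}
\item the dyadic cube $Q_a$ of side $2^{-k}$ that contains $x_j$;
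\item whether $\omega^j$ is an $m$-seed;
\item for each dyadic cube $Q$ of side $2^{-k}$, the number $p_a(Q)=2^{-k}\lfloor2^k\inf_{\overline Q}(1-e^{-\ell_j})\rfloor$.
\end{itemize}
Discard the types of zero intensity. There are finitely many types in each cube.

Call a type \emph{present} if some vertex has that type. For each present type choose a representative vertex, independently of the $\xi_{ij}$. For types $a\ne b$ with representatives $i,j$, declare the edge $(a,b)$ open if $1-e^{-\xi_{ij}}<p_a(Q_b)$. If either type is absent, use an auxiliary exponential variable instead. We call this the \emph{level $k$ model}. We write $a\to b$ if there is an open path from $a$ to $b$ on which all types after $a$ are present.

The model has three properties that we need.

(A1) The presence variables and the edge variables are all independent, and their law is invariant under $\Z^d$. An open edge between present types gives an edge between their representatives.

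(A2) By (\ref{girs}), the types and the edge probabilities do not depend on $\beta>0$ or $\gamma\ge0$. The presence probabilities are continuous in $(\beta,\gamma)$.

(A3) Almost surely, each path of the graph that ends at a seed is, for all large $k$, a path of representatives joined by open edges.

To see (A3), note that $p_a(Q_b)\to1-e^{-\ell_i(x_j)}$ by lower semicontinuity. Also, any vertex with the same type as $i$ at a high level has $\ell$ bounded below on a fixed cube. Such vertices are locally finite and have distinct roots, so $i$ is eventually the only vertex of its type.

Replace each type by an entrance and an exit, joined by an edge that is open when the type is present. Then $a\to b$ means that the exit of $a$ leads to the exit of $b$. So Theorem \ref{select} applies to any finite part of the model, and it still applies after conditioning on some of the variables.

\subsection{A block estimate}

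Fix $\epsilon=10^{-3}$ and $\delta=\exp(-2/\epsilon^2)$. Given an integer $n$, define the \emph{cells} $R_z=4nz+[-2n,2n)^d$ for $z\in\Z^d$. Let $A_z$ be the set of seed types $a$ with $Q_a\subseteq B(4nz,n/4)$.

\begin{Lemma} \label{block}
There exist $m,n,k$ such that the sets $A_z$ are non-empty and, for all nearest neighbours $z,z'$ and all $a\in A_z$,
\begin{equation} \label{B}
P[\,a\not\to A_{z'}\mbox{ in }R_z\cup R_{z'}]<\frac{\epsilon\delta}{2d}.
\end{equation}
With $m,n,k$ fixed, (\ref{B}) continues to hold in a neighbourhood of $(\beta,\gamma)$.
\end{Lemma}

\pf Let $\eta>0$ be small, take $m$ from Lemma \ref{onestep}, and let $n$ be large. We may suppose that $z=0$ and $z'=\e$. For $0\le l\le4$ let $A^l$ be the set of seed types with cube in $B(ln\e,n/4)$. We first show that, for large $k$,
\begin{equation} \label{step}
P[\,a\not\to A^{l+1}\mbox{ in }R_0\cup R_{\e}]\le2\eta\quad\mbox{for all $a\in A^l$ and $l\le3$}.
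\end{equation}

Let $x$ be an integer point of $B(ln\e,n/4+2)$. Apply Lemma \ref{onestep} with centre $x$ and radius $n'=|(l+1)n\e-x|$, aiming at the point $(l+1)n\e$. The ball $B(x,n')$ lies in $R_0\cup R_\e$, and the target ball lies in $B((l+1)n\e,n/4)$.

In the level $k$ model, consider a source with an edge of probability $1/2$ to each type whose cube meets $B(x,m)$. By (A3), for large $k$ it leads to $A^{l+1}$ in $R_0\cup R_\e$ with probability greater than $1-\eta$. One value of $k$ serves for the finitely many choices of $x$, $l$ and $\e$.

Given $a\in A^l$, choose $x$ with $Q_a\subseteq x+[0,1)^d$. Since $a$ is a seed type, $p_a(Q)\ge1/2$ whenever $Q$ meets $B(x,m)$. So the edges out of $a$ dominate those of the source. The probability that the source uses the type $a$ itself is at most $P[a\mbox{ is present}]\le C2^{-kd}$. This proves (\ref{step}).

Now fix $a\in A^0$ and let $\pi_l=P[a\not\to A^l\mbox{ in }R_0\cup R_\e]$. Apply Theorem \ref{select} with the target set $A^l$ and the events $E_b=\{b\to A^{l+1}\mbox{ in }R_0\cup R_\e\}$. This gives
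\[ \pi_1\le2\eta,\qquad \pi_{l+1}\le2\eta+\sqrt{2/\log(1/\pi_l)} . \]
So $\pi_4<\epsilon\delta/(2d)$ if $\eta$ was chosen small enough. The last claim follows from (A2), since (\ref{B}) amounts to finitely many strict inequalities, each involving finitely many variables. \qed

\subsection{An embedded site percolation}

Let $\mathcal F_z$ be generated by the presence variables of the types in $R_z$ and by the edges leaving those types. These $\sigma$-fields are independent. For $a\in A_z$ define
\[
E_a=\Big\{P[\,a\to A_{z'}\mbox{ in }R_z\cup R_{z'}\mid\mathcal F_z]\ge1-\delta\ \mbox{ for every neighbour $z'$ of $z$}\Big\}.
\]
This is an increasing event in $\mathcal F_z$, and it does not depend on the presence of $a$. Under (\ref{B}), Markov's inequality gives $P[E_a^c]\le\epsilon$.

\begin{Lemma} \label{embed}
Assume (\ref{B}). Let $\mathcal O\subseteq\Z^d$, $z_0\in\mathcal O$ and $a_0\in A_{z_0}$. Consider the set of $z$ such that $a_0\to A_z$ in $\bigcup_{y\in\mathcal O}R_y$. Conditionally on $\mathcal F_{z_0}$, and on the event $E_{a_0}$, this set stochastically dominates the cluster of $z_0$ in site percolation on $\mathcal O$ with density $1-2\epsilon$ and with $z_0$ open.
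\end{Lemma}

\pf We examine sites one at a time and declare some of them good. Each good site $z$ will carry a type $a(z)\in A_z$ such that $a_0\to a(z)$ and $E_{a(z)}$ occurs. Initially $z_0$ is good, with $a(z_0)=a_0$.

At each step choose an unexamined $z\in\mathcal O$ that has a good neighbour $y$, and reveal $\mathcal F_z$. Declare $z$ good if there is an $a\in A_z$ such that $a(y)\to a$ in $R_y\cup R_z$ and $E_a$ occurs. In that case let $a(z)$ be the first such type.

Given everything revealed before this step, $\mathcal F_z$ has its original law. Because $E_{a(y)}$ occurs, the conditional probability that $a(y)\not\to A_z$ in $R_y\cup R_z$ is at most $\delta$. Apply Theorem \ref{select} with the variables of $\mathcal F_y$ frozen. It shows that $z$ fails to be good with conditional probability at most
\[ \epsilon+\sqrt{2/\log(1/\delta)}=2\epsilon. \]
The lemma follows by coupling each step with an independent Bernoulli variable, as in \cite{GM}. \qed

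\medskip\noindent\textbf{Proof of Theorem \ref{death}.} By Lemma \ref{block}, the estimate (\ref{B}) holds at all parameters near $(\beta,\gamma)$. Site percolation on $\Z^d$ with density $1-2\epsilon$ is supercritical. So at these parameters Lemma \ref{embed} shows that, with positive probability, $a_0$ is present and its representative escapes. By Lemma \ref{escape} life is possible. This proves openness.

If life were possible at $(\beta,\Psi(\beta))$, it would be possible at some $(\beta,\gamma)$ with $\gamma>\Psi(\beta)$, which is false. \qed

\section{The front} \label{s5}

Fix $0<\gamma<\Psi(\beta)$ and take $m,n,k$ from Lemma \ref{block}. Choose $\beta'<\beta$ so that (\ref{B}) holds at $(\beta',\gamma)$. Colour the vertices independently: white with probability $\beta'/\beta$, and otherwise red, green or blue with equal probabilities. Lemma \ref{embed} applies to the white vertices. The other colours will be used to enter and leave white paths.

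A \emph{large seed} is an $8n$-seed of size at most $k_1$, where $k_1$ is fixed so that large seeds have positive intensity. A large seed has an edge to any given vertex rooted in the same cell with probability at least $1/2$.

\noindent\textbf{Notation.} In this section $\rho$ is a large integer, $r=\rho^{1/8}$, and $w$ is a multiple of $4n$ in $[3r,4r]$. A big vertex has a \emph{$\rho$-future} if it leads to a big vertex at distance at least $\rho$ from it. It has a \emph{$\rho$-past} if a big vertex at distance at least $\rho$ leads to it.

\subsection{Crossing a corridor}

A \emph{corridor} is a union of cells of one of two shapes. It is either a box with all sides in $[w,5\rho]$, or the shell of thickness $w$ between two concentric cubes with sides in $[w,\rho]$.

\begin{Lemma} \label{corridor}
There is a $c_1>0$ such that the following holds for large $\rho$. Add to the graph a large seed $i$ and any vertex $j$, both rooted in the same corridor. With probability at least $c_1$ there is a path from $i$ to $j$ in the corridor whose intermediate vertices are white or blue and have size at most $r$.
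\end{Lemma}

\pf First consider site percolation of density $1-2\epsilon$ on the cells of the corridor. Any two cells are joined by at most $3d$ segments parallel to the axes. Each segment is a side of a planar rectangle in the corridor, of width at least $cr$ and length at most $C\rho$.

If the two ends of such a segment are not connected in the rectangle, then a closed path, with diagonal steps allowed, runs from the segment to another side. This has probability at most
\[ 2\sum_{l\ge1}(16\epsilon)^l+C\rho(16\epsilon)^{cr}<\tfrac12 . \]
By Harris' inequality, any two cells are connected with probability at least $2^{-3d}$.

Let $R_z$ and $R_{z'}$ be the cells of $i$ and $j$, and fix $a_0\in A_z$. With probability bounded below, $a_0$ is present in the white model, $E_{a_0}$ occurs, and $i$ has an edge to the representative of $a_0$. By Lemma \ref{embed}, with conditional probability at least $2^{-3d}$ this representative leads to a white seed with type in $A_{z'}$. With probability bounded below, that seed has an edge to a blue large seed rooted in $R_{z'}$. The blue seed has an edge to $j$ with probability at least $1/2$. \qed

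\subsection{Long paths communicate}

Let $B=B(0,2\rho^{20})$, and let $\Lambda$ be the set of $x\in4n\Z^d$ with $|x|\le\frac32\rho^{20}$. Let $\mathcal G_\rho$ be the event that all of the following hold.
\begin{enumerate}
\item[(a)] Every vertex $j$ with $\mathrm{dist}(x_j,B)\le\|\omega^j\|$ has size at most $r$.
\item[(b)] Every path of small vertices that starts in $B$ has total size at most $r$.
\item[(c)] For each $x\in\Lambda$, at most $\rho^{7/2}$ big vertices are rooted in $B(x,\rho)$.
\item[(d)] For each $x\in\Lambda$, some big vertex rooted in $B(x,\rho/20)$ has a $\rho$-future and a $\rho$-past.
\item[(e)] Let $x\in\Lambda$ and let $i,j$ be big vertices rooted in $B(x,\rho/10)$. If $i$ has a $\rho$-future and $j$ has a $\rho$-past, then $i$ leads to $j$ in $B(x,\rho)$.
\end{enumerate}
Conditions (a) and (b) have the following consequence.
\begin{quote}
$(\star)$ Take two vertices of a path with no big vertex strictly between them, one of them rooted in $B(0,\frac74\rho^{20})$. Their roots are within distance $2r$, and the path takes time at most $2r^2$ between them.
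\end{quote}

\begin{Proposition} \label{good}
For large $\rho$ we have $P[\mathcal G_\rho^c]\le\exp(-c\rho^{1/8})$. On $\mathcal G_\rho$, if $i$ has a $\rho$-future, $j$ has a $\rho$-past and both are rooted in $B(0,\rho^{20})$, then
\begin{equation} \label{comm}
T(i,j)\le\rho^5(1+|x_i-x_j|).
\end{equation}
\end{Proposition}

\pf The probabilities that (a), (b) and (c) fail are bounded using (\ref{exptail}), Lemma \ref{small} and Poisson tails respectively.

For (d), take $c\rho/r$ disjoint box corridors parallel to the first axis. Choose them within distance $\rho/40$ of the line through $x$, and extending a distance at least $2\rho$ on both sides of $x$. By Lemma \ref{corridor}, each independently has probability at least $c$ of containing a path from a red large seed at one end to a green large seed at the other. By $(\star)$, such a path has a big vertex within $2r$ of the middle of the box, and this vertex is as required. So, apart from the failure of (a) or (b), condition (d) fails at $x$ with probability at most $e^{-c\rho/r}$.

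For (e), take cubes $O_0\subset O_1\subset\dots\subset O_N$ that are unions of cells centred at $x$. Choose them with half-sides in $[\rho/10,\rho/3]$ that increase by $w$ at each step, and with $N\ge\rho/(20r)$. Keep only the vertices of size at most $r$, and add two big vertices $i,j$ of size at most $r$ rooted in $O_0$.

Let $F_l$ be the set of vertices to which $i$ leads in $O_l$, and let $H_l$ be the set of vertices that lead to $j$ in $O_l$. Let $U_l$ be the event that
\begin{itemize}
\item $j\notin F_l$;
\item $F_l$ contains a big vertex rooted outside $O_{l-1}$;
\item $H_l$ contains a vertex rooted outside $O_{l-1}$.
\end{itemize}
We claim that on $\{j\notin F_l\}$, conditionally on the explorations up to stage $l$, the event $U_{l+1}$ has probability at most $1-c$. Put $Y=Y_{F_l}(O_l^c)$. Let $Y'$ be the conditional mean of the number of vertices rooted outside $O_l$ that have an edge into $H_l$; this number is conditionally Poisson. There are three cases.

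If $Y\le1/(2K)$, note that on $U_{l+1}$ there is a path from $i$ to a big vertex outside $O_l$ that avoids $H_l$. After its last visit to $F_l$ this path uses only unrevealed vertices, and the first of them is rooted outside $O_l$. So $F_l$ continues through $O_l^c$, which has probability at most $1/2$ by (\ref{cont}).

If $Y'\le1/2$, note that $U_{l+1}$ requires an edge into $H_l$ from outside $O_l$. This has probability at most $1/2$.

In the remaining case both $Y$ and $Y'$ are bounded below. Then, with probability at least $c$, a red large seed outside $O_l$ receives an edge from $F_l$, and a green vertex outside $O_l$ has an edge into $H_l$. Edges have length at most $r$, so both vertices are rooted in the corridor $O_{l+1}\setminus O_l$. The white and blue vertices of this corridor are unrevealed. By Lemma \ref{corridor} they join the red vertex to the green one with probability at least $c_1$, and then $j\in F_{l+1}$. This proves the claim.

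Hence $P[U_1\cap\dots\cap U_N]\le e^{-c\rho/r}$. Suppose that (a) and (b) hold and that (e) fails for $i,j$. The paths that give the future of $i$ and the past of $j$ both leave $O_N$. So by $(\star)$ all the events $U_l$ occur. By the Mecke formula, the probability that such a pair exists near $x$ is at most $C\rho^{2d}e^{-c\rho/r}$. Summing over $x\in\Lambda$ proves the bound on $P[\mathcal G_\rho^c]$.

By (c) and $(\star)$, the path in (e) takes time at most $2r^2\rho^{7/2}\le\rho^4$. To prove (\ref{comm}), follow a nearest neighbour path in $\Lambda$ from near $x_i$ to near $x_j$, with at most $C(1+|x_i-x_j|)$ steps. Choose a vertex as in (d) at each of its points, and use (e) to go from $i$ through these vertices to $j$. \qed

\subsection{The speed}

Let $\rho_0$ be the smallest integer, large enough for Proposition \ref{good}, such that $\mathcal G_\rho$ holds for all $\rho\ge\rho_0$. It has moments of all orders. Let $\mathcal K$ be the set of big vertices that have a $\rho$-future and a $\rho$-past for every $\rho$.

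Let $\rho\ge\rho_0$, and take a vertex rooted in $B(0,\rho^{20})$ with a $\rho$-future and a $\rho$-past. By (\ref{comm}) it is connected in both directions to the vertex given by (d) at the origin for $\rho+1$. By induction it is connected in both directions to the corresponding vertex at every larger scale, so it belongs to $\mathcal K$. Let $i(x)$ be the vertex of $\mathcal K$ whose root is nearest to $x$. Then
\begin{equation} \label{near}
|x_{i(x)}-x|\le\rho\quad\mbox{whenever $\rho\ge\rho_0$ and $|x|\le\rho^{20}/2$}.
\end{equation}
Put $S(x,y)=T(i(x),i(y))$. This field satisfies the triangle inequality, and its law is invariant under translations and rotations.

\begin{Lemma} \label{kingman}
There is a constant $\kappa<\infty$ such that, almost surely, $S(0,x)/|x|\to\kappa$ as $|x|\to\infty$ in $\Z^d$.
\end{Lemma}

\pf Let $\Gamma(x)=\sup\{S(y,y'):y,y'\in B(x,2)\}$. By (\ref{comm}) and (\ref{near}), $\Gamma(0)\le C\rho_0^6$, so $\Gamma(0)$ has all moments. The function $t\mapsto E[S(0,t\e)]$ is subadditive, locally bounded and independent of the unit vector $\e$. Let $\kappa$ be its asymptotic slope. Kingman's theorem gives $S(0,lx)/l\to\kappa|x|$ almost surely, for every $x\in\Z^d$.

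Extend $f(x)=S(0,x)$ multilinearly from $\Z^d$ to $\R^d$, and put $f_t(x)=f(tx)/t$. For large $t$,
\[ \int_{B(0,1)}|\nabla f_t|^4dx\le Ct^{-d}\sum_{x\in\Z^d,\,|x|\le2t}\Gamma(x)^4 . \]
The right side is almost surely bounded by the ergodic theorem. Since $4>d$, Morrey's inequality shows that the $f_t$ are equicontinuous on the unit ball. They converge to $\kappa|x|$ at rational points, and hence uniformly. \qed

The next lemma bounds the speed from above. Put $\lambda=\sqrt{\beta-\gamma}$.

\begin{Lemma} \label{limit}
There is an $\alpha\in(0,2\lambda^2)$ such that the following holds almost surely for all large $t$. Every path that starts in $B(0,t^2)$ and ends at a big vertex has displacement $x$ and time $\tau$ satisfying
\[ \lambda|x|_\infty\le\alpha\tau+\sqrt t . \]
In particular $\kappa\ge\lambda/\alpha>1/(2\lambda)$.
\end{Lemma}

\pf For a unit vector $\e$ and $\alpha>\lambda^2-\gamma$, put
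\[
\chi(\alpha)=\beta\,\N\Big[\int_{\R^d}\int_0^\infty e^{\lambda\e\cdot y-\alpha s}e^{-\ell(s,y)}d_s\ell(s,y)\,dy\Big]
<\frac{\beta}{\alpha+\gamma-\lambda^2}.
\]
The bound comes from dropping the factor $e^{-\ell}$, and this makes it strict. The right side equals one at $\alpha=2\lambda^2$. Since $\chi$ is continuous, $\chi(\alpha)<1$ for some $\alpha\in(0,2\lambda^2)$.

Sum $e^{\lambda\e\cdot x-\alpha\tau}$ over all paths that start in a unit cube and end at a big vertex. By the Mecke formula the sum has mean $\beta\N[\|\omega\|>2^{-k_0}]\sum_{l\ge0}\chi(\alpha)^l<\infty$. Apply Markov's inequality in the $2d$ coordinate directions, and then the Borel--Cantelli lemma. For the last claim, consider paths from $i(0)$ to $i(t\e)$, where $\e$ is a coordinate vector. \qed

We define $c_*=1/\kappa$. Then $0<c_*<2\sqrt{\beta-\gamma}$.

\subsection{Completion of the proof of Theorem \ref{front}}

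Call a vertex $j$ \emph{reached} if $T_j<\infty$.

\begin{Lemma} \label{times}
Almost surely on survival, every vertex of $\mathcal K$ is reached. The times $T_j$ are bounded over the reached vertices rooted in any bounded set. Moreover $T_j/|x_j|\to\kappa$ as $|x_j|\to\infty$, uniformly over reached vertices.
\end{Lemma}

\pf By Lemma \ref{escape}, some reached big vertex has a $\rho$-future for every $\rho$. By (\ref{comm}) it leads to every vertex of $\mathcal K$.

Take $\rho\ge\rho_0$ so large that $\ell_o$ vanishes outside $B(0,r)$. By $(\star)$, a reached vertex rooted in $B(0,\rho)$ is reached at most $2r^2$ after $\zeta_o$, or at most $2r^2$ after one of the finitely many reached big vertices rooted in $B(0,2\rho)$. This gives the second claim.

Let $j$ be reached, with $|x_j|$ large. Put $\rho=\lceil|x_j|^{1/10}\rceil$ and let $y$ be an integer point nearest to $x_j$. Take a path from $o$ to $j$ of time at most $T_j+1$. By $(\star)$, its first big vertex is within $3r$ of the origin, successive big vertices are within $2r$ of each other, and its last big vertex $j'$ is within $2r$ of $x_j$. So $j'$ has a $\rho$-past, and by (\ref{comm}) and (\ref{near})
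\[ T_j\le T_{i(0)}+S(0,y)+T(i(y),j')+2r^2\le T_{i(0)}+S(0,y)+C\rho^6 . \]

For the converse, let $i'$ be the first big vertex of the path outside $B(0,2\rho)$, and let $j''$ be the last big vertex outside $B(x_j,2\rho)$. Then $i'$ has a $\rho$-past and $j''$ has a $\rho$-future. Their roots are within $3\rho$ of $0$ and $x_j$ respectively. Hence
\[ S(0,y)\le T(i(0),i')+(T_j+1)+T(j'',i(y))\le T_j+C\rho^6 . \]
Since $\rho^6=o(|x_j|)$, the last claim follows from Lemma \ref{kingman}. \qed

\medskip\noindent\textbf{Proof of Theorem \ref{front}.} Work on the event of survival. By (a), all vertices with $|x_j|$ large have $\|\omega^j\|\le|x_j|^{1/4}$, and so $\zeta_j\le|x_j|^{1/2}$.

A vertex $j$ contributes to $\int_t^{t+1}u_s\,ds$ only if $T_j\le t+1$ and $T_j+\zeta_j\ge t$. For large $t$ this excludes $o$. By Lemma \ref{times} it forces $|x_j|=c_*t+o(t)$, uniformly over such $j$. Since $u$ is continuous, every point of $\mathrm{supp}(u_t)$ has modulus $c_*t+o(t)$.

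It remains to find mass in every direction. Fix a unit vector $\e$ and $\eta>0$, and let $i=i((1+\eta)c_*t\e)$. By Lemma \ref{times} and (\ref{near}), $T_i=(1+\eta)t+o(t)$. Take a path from $o$ to $i$ of time at most $T_i+1$, and let $j$ be its last vertex with $T_j<t$. The next vertex $j^+$ satisfies
\[ t\le T_{j^+}\le T_j+\tau_{jj^+}<T_j+\zeta_j . \]
So $u_t\ge\omega^j_{t-T_j}\ne0$. As above $|x_j|=c_*t+o(t)$. Therefore $\mathrm{supp}(u_t)$ has a point within $o(t)$ of $x_j$, and $T_j=t-o(t)$.

The part of the path from $j$ to $i$ takes time at most $T_i+1-T_j=\eta t+o(t)$. Lemma \ref{limit} gives $|x_j-x_i|\le C\eta t+o(t)$. Hence
\[ \limsup_{t\to\infty}\ \mathrm{dist}\big(c_*\e,\ t^{-1}\mathrm{supp}(u_t)\big)\le C\eta . \]
Let $\eta\downarrow0$, and let $\e$ range over a countable dense subset of the unit sphere. \qed

\section{Death for small $\beta$ in dimension $d=2$} \label{s6}

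When $d=2$, the expected number of excursions of size greater than $r$ rooted in a ball of radius $r$ is at most $C\beta$, whatever the value of $r$. This allows us to use the multiscale argument that Gou\'er\'e \cite{Go1} gave for the Boolean model.

\begin{Proposition} \label{smallbeta}
If $d=2$, $\gamma=0$ and $\beta$ is small enough, then death is certain.
\end{Proposition}

\pf Assume $\beta\le1$; the constants below do not depend on $\beta$. Let $\mathcal A(x,r)$ be the event that a path of vertices of size at most $r$ starts in $B(x,r)$ and leaves $B(x,2r)$. It depends only on the vertices rooted in $B(x,3r)$. Let $p(r)$ be its probability.

By (\ref{tails}), except on an event of probability $C\beta$, all vertices rooted in $B(0,60r)$ have size at most $r$. A path that realizes $\mathcal A(0,20r)$ then visits both $\{20r\le|x|\le21r\}$ and $\{30r\le|x|\le31r\}$. Cover each annulus by a bounded number of balls of radius $r$ centred in it. Then $\mathcal A(x,r)$ and $\mathcal A(x',r)$ occur for one centre in each annulus, and these two events are independent. So, for some $C_1\ge1$,
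\[ p(20r)\le C_1p(r)^2+C_1\beta . \]

Lemma \ref{small} gives $p(r)\le Cr^24^{-r}+C\beta r^2$ for integers $r\ge2$. Choose $r_1$ large and then $\beta$ small, so that $p(r_1)\le1/(2C_1)$ and $C_1\beta\le1/(4C_1)$. By induction $p(r)\le1/(2C_1)\le1/2$ for all $r=20^lr_1$.

For these $r$, the probability that some vertex rooted in $B(0,r)$ escapes is at most $1/2+C\beta$. For small $\beta$ this is bounded away from one. By Lemma \ref{escape}, life is not possible. \qed

\end{document}
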